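\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks[4]

\newcommand{\R}{\mathbb{R}}
\newcommand{\pt}{\partial}
\newcommand{\al}{\alpha}
\newcommand{\ep}{\varepsilon}
\newcommand{\jD}{\langle D\rangle}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title[Scattering for gravity-capillary waves]
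{Long range scattering for gravity-capillary\\ water waves in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 76B15; Secondary 35B40, 76B45}
\keywords{Water waves with surface tension, scattering problem}

\begin{abstract}
We study the final state problem for two dimensional water waves of infinite
depth with both gravity and surface tension. The final state may have any
size. Its Fourier transform is a compactly supported Gevrey function of order
less than $3/2$, and its support satisfies an explicit condition which allows
three-wave resonances. We construct a solution on a half line $[T,\infty)$
which converges to the corresponding linear wave with a logarithmic phase
correction. To our knowledge, these are the first nontrivial solutions of this
system that are shown to exist for all large times and to disperse.
\end{abstract}

\maketitle

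\section{Introduction}

We are concerned with the long time behavior of two dimensional
gravity-capillary water waves of infinite depth:
\begin{equation}\label{WW}
\left\{
\begin{aligned}
\pt_t\eta&=G(\eta)\psi,\\
\pt_t\psi&=-\eta+\pt_x\Big(\frac{\eta_x}{\sqrt{1+\eta_x^2}}\Big)
-\frac12\psi_x^2+\frac{(G(\eta)\psi+\eta_x\psi_x)^2}{2(1+\eta_x^2)},
\end{aligned}
\right.
\qquad x\in\R.
\end{equation}
Here $\eta$ is the height of the free surface, $G(\eta)$ is the
Dirichlet--Neumann operator of the domain $\{y<\eta\}$, and $\psi$ is the trace
of the velocity potential, defined up to a function of $t$. System (\ref{WW})
describes ripples on a perfect irrotational fluid. All positive values of
gravity and surface tension reduce to it by scaling. For the local Cauchy
theory we refer to \cite{ABZ,PN}.

In terms of $u=\jD\eta+i|D|^{1/2}\psi$, the linearization of (\ref{WW}) at rest is
\[
\pt_tu+i\Lambda(D)u=0,\qquad \Lambda(\xi)=\sqrt{|\xi|+|\xi|^3}.
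\]
Away from the zeros of $\Lambda''$, linear waves decay like $t^{-1/2}$. Cubic
terms are therefore of long range, and quadratic terms are stronger still. If
only one of the two restoring forces is present, the quadratic terms can be
removed by a normal form. Small localized data then give global solutions with
a logarithmic phase correction. This was proved for gravity waves by Ionescu
and Pusateri \cite{IP1} and by Alazard and Delort \cite{AD}; see also
\cite{IT1,AIT}. For capillary waves it was proved in \cite{IP2,IT2}.

For (\ref{WW}) the normal form is obstructed by the three-wave resonances
\begin{equation}\label{res}
\Lambda(\xi_1+\xi_2)=\Lambda(\xi_1)+\Lambda(\xi_2).
\end{equation}
Every $\xi_1>0$ takes part in such a resonance. Every frequency larger than
$\sqrt2$ is the sum of a resonant pair, which is the classical criterion for
the instability of a wave train \cite{Has}. In three dimensions, where the
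decay is faster, small data global existence with both forces is due to Deng,
Ionescu, Pausader and Pusateri \cite{DIPP}. In two dimensions there are long
time results for periodic waves \cite{BD,BFF}. There are also special global
solutions: solitary waves \cite{IK}, quasi-periodic waves \cite{BM} and, in
finite depth, multi-solitons \cite{MRT}. None of these decays in time. To our
knowledge, it has been open whether (\ref{WW}) has any nontrivial solution
which exists for all large times and disperses.

We answer this question by solving a final state problem. For a given
$\varphi_+$, define the asymptotic profile
\begin{equation}\label{prof}
\begin{aligned}
u_+(t)&=e^{-it\Lambda(D)}\mathcal F^{-1}\big[\hat\varphi_+e^{iS_+(t,\cdot)}\big],\\
S_+(t,\xi)&=-\frac{|\xi|^3(8+\xi^2+2\xi^4)\,|\hat\varphi_+(\xi)|^2}
{16(1+\xi^2)(1-2\xi^2)\Lambda(\xi)|\Lambda''(\xi)|}\log t.
\end{aligned}
\end{equation}
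We call a compact set $K\subset\R$ \emph{admissible} if
\begin{itemize}
\item[(A1)] $K$ does not contain $0$, a zero of $\Lambda''$, or any of the
points $\pm n^{-1/2}$, $n=2,3,\dots$;
\item[(A2)] $\Lambda'$ is injective on $K$.
\end{itemize}
The zeros of $\Lambda''$ are given by $\xi^2=2/\sqrt3-1$. Hence every compact
subset of $\{|\xi|>2^{-1/2}\}$ is admissible. Nothing is assumed about
(\ref{res}) beyond (A1).

\begin{theorem}[Long range scattering]\label{main}
Let $1<s<3/2$. Assume that $\hat\varphi_+$ is supported in an admissible set
$K$ and that, for some $C_0>0$,
\[
\|\pt_\xi^l\hat\varphi_+\|_{L^\infty}\le C_0^{l+1}(l!)^s,\qquad l=0,1,2,\dots.
\]
Then for every integer $N\ge4$ and every $0<\beta<1/2$ there exist $T\ge3$ and
a solution $(\eta,\psi)$ of (\ref{WW}) on $[T,\infty)$ such that
$u=\jD\eta+i|D|^{1/2}\psi\in C([T,\infty);H^N(\R))$ and, for $t\ge T$,
\begin{align}
\|u(t)-u_+(t)\|_{H^N}&\le Ct^{-\beta},\label{conv}\\
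\|\eta(t)\|_{W^{N,\infty}}+\|\psi_x(t)\|_{W^{N,\infty}}&\le Ct^{-1/2}.\label{decay}
\end{align}
No smallness of $\varphi_+$ is required.
\end{theorem}

Let us describe the proof. We follow the plan of Saut and Segata \cite{SS},
who treated a Schr\"odinger equation with second and fourth order dispersion by
the method of Ozawa \cite{O} and of Hayashi and Naumkin \cite{HN}. One inserts
a logarithmic phase into the linear wave, refines its stationary phase
approximation until the $L^2$ error outweighs the loss in the nonlinear
estimate, and solves backward from $t=\infty$. In \cite{SS} a rate slightly
better than $t^{-1/2}$ is enough.

For (\ref{WW}) we do not attempt a normal form. Our energy estimate therefore
loses a factor $\exp(Ct^{1/2+\delta/2})$, with $\delta>0$ small, and no power
of $t$ is enough. We refine the profile about $t^{1/2+\delta}$ times, which
leaves an error $O(\exp(-t^{1/2+\delta}))$. The $j$-th refinement costs two
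derivatives of the amplitude, that is, about $j^{2s}$. It gains $t^{-1}$, and a
further factor $j^{-1}$ from an integration in time. We can thus continue while
$j^{2s-1}\ll t$, and this is the origin of the condition $s<3/2$.

Several other ingredients have precedents. Large final states for
Schr\"odinger equations were handled by linearizing at the profile in
\cite{KM,SW}. A quasilinear final state problem was solved in \cite{Y}, and
Gevrey spaces were used for long range scattering in \cite{GV}. Exponential
accuracy by iteration on shrinking domains is familiar from averaging theory
\cite{Ne}. Analyticity was used against quadratic resonances, on finite time
intervals, in \cite{DHSZ}. The use of accurate approximate solutions and of
time derivatives in energy estimates for capillary waves follows \cite{RT,MRT}.

\begin{remark}
If $\varphi_+\ne0$, the solution is not asymptotically free. Indeed,
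$\|\hat\varphi_+(e^{iS_+(zt)}-e^{iS_+(t)})\|_{L^2}$ is independent of $t$ and
positive for some $z>1$. So $e^{it\Lambda(D)}u(t)$ has no limit in $L^2$.
\end{remark}

\begin{remark}
Theorem \ref{main} does not address the Cauchy problem for arbitrary small
data, and we do not claim that (\ref{conv}) determines $u$ uniquely. At the
points $\pm n^{-1/2}$ the $n$-th harmonic is resonant and our construction
breaks down. Condition (A2) ensures that each ray $x=vt$ carries only one wave.
\end{remark}

We fix some notation. The Fourier transform $\mathcal Ff=\hat f$ is unitary,
$D=-i\pt$ and $\langle\xi\rangle=(1+\xi^2)^{1/2}$. Let $P$ be the projection
onto negative frequencies. We call $f$ \emph{holomorphic} if $Pf=f$. Products
of holomorphic functions are holomorphic, and such functions satisfy
$f=2P\re f=2iP\im f$. For a pair $U=(W,Q)$, with $Q$ taken modulo constants, put
\[
\|U\|_{\cH^\sigma}=\|W\|_{H^{\sigma+1}}+\||D|^{1/2}Q\|_{H^\sigma}.
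\]
The space $\cH^\sigma$ consists of the holomorphic pairs with finite norm.
Since $s<3/2$, we can fix $0<\delta<1/100$ such that $5\delta\le\frac12-\beta$ and
\begin{equation}\label{par}
\rho(2s'-1)\le1-20\delta,\qquad\text{where}\quad\rho=\tfrac12+\delta,\quad s'=(1+\delta)s.
\end{equation}
We also set $\ep=\delta/4$. Constants $C,c>0$ may depend on $\varphi_+$,
$\delta$ and the number of derivatives under consideration.

Section 2 contains the linear estimates. In Section 3 we construct the refined
profile, and in Section 4 we prove Theorem \ref{main}.

\section{Linear Estimates}

We use the holomorphic coordinates of \cite{DKSZ,HIT,IT2}. The surface is the
curve $\al\mapsto Z=\al+W(t,\al)$, and the holomorphic pair $U=(W,Q)$ is
related to $(\eta,\psi)$ by
\begin{equation}\label{conf}
\im W=\eta(t,\re Z),\qquad\re Q=\psi(t,\re Z).
\end{equation}
Set
\[
J=|Z_\al|^2,\quad R=\frac{Q_\al}{Z_\al},\quad
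F=P\Big[\frac{Q_\al-\bar Q_\al}{J}\Big],\quad
\kappa=J^{-1/2}\im\frac{Z_{\al\al}}{Z_\al},
\]
and define $\cE(U)=(\cE^1,\cE^2)$ by
\[
\cE^1=W_t+FZ_\al,\qquad\cE^2=Q_t+FQ_\al-iW+P[|R|^2-2\kappa].
\]
For every holomorphic pair we have
\begin{equation}\label{real}
\begin{aligned}
\im(\bar Z_\al\cE^1)&=\im(\bar Z_\al W_t+Q_\al),\\
\re(\cE^2-R\cE^1)&=\re(Q_t-RW_t)+\tfrac12|R|^2+\im W-\kappa.
\end{aligned}
\end{equation}
The right hand sides are the kinematic and Bernoulli conditions. As
$\cE^1/Z_\al$ and $\cE^2-R\cE^1$ are holomorphic, (\ref{WW}) is equivalent to
$\cE(U)=0$ whenever $\|W_\al\|_{L^\infty}<1/2$.

We write
\[
\cE(U)=\pt_tU-\cA U-\cN(U),\qquad\cA U=(-Q_\al,\,i\jD^2W).
\]
The term $\cN$ is at least quadratic and depends only on $\pt_\al U$. The
following facts hold for $\sigma\ge0$. First, $\cA$ maps $\cH^{\sigma+3/2}$
into $\cH^\sigma$, and
\begin{equation}\label{ell}
\|U\|_{\cH^{\sigma+3/2}}\le C(\|\cA U\|_{\cH^\sigma}+\|U\|_{\cH^0}).
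\end{equation}
Second, $\cN$ is a smooth map from
$\cH^{\sigma+3/2}\cap\{\|W_\al\|_{L^\infty}<1/2\}$ into $\cH^\sigma$. Its
derivatives are bounded when $\pt_\al U$ is bounded in
$H^{\sigma+3/2}\times H^{\sigma+1}$. This follows from the algebra property of
$H^{\sigma+1}$ and $H^{\sigma+3/2}$, because $\kappa$ is linear in $W_{\al\al}$.

\begin{lemma}\label{loc}
Let $U(t_1)\in H^\infty\times H^\infty$ be holomorphic, with
$\|W_\al\|_{L^\infty}<1/4$. Then $\cE(U)=0$ has a solution which is smooth in
$t$ with values in $H^\infty\times H^\infty$. It can be continued backward as
long as $\|W_\al\|_{L^\infty}\le1/4$ and $\|U\|_{\cH^4}$ remains bounded.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{loc}]
The system (\ref{WW}) is reversible. By \cite{ABZ}, it is locally well-posed in
$H^{\sigma+1/2}\times H^\sigma$ for $\sigma>5/2$. By the blow-up criterion of
\cite{PN}, the solution stays in this space while
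$\|\eta\|_{H^4}+\|\psi_x\|_{H^2}$ is bounded.

It remains to recover $W$ from (\ref{conf}). The linearization of the first
equation in (\ref{conf}) is $w\mapsto\im w-\eta_x\re w$. It is invertible on
holomorphic $L^2$ functions, since $|\eta_x|\le1/3$ and
$\|\re w\|_{L^2}=\|\im w\|_{L^2}$. By differentiation it is also invertible on
$H^2$. The implicit function theorem in $H^2$ gives $W$ locally in time.
Differentiating (\ref{conf}) shows that $W$ and $Q$ are smooth as long as
$\eta$ and $\psi$ are.
\end{proof}

Next we introduce the leading term of the profile. By (A1) and (A2), there is a
finite union $I\supset\Lambda'(K)$ of bounded open intervals with the following
property. The inverse of $\Lambda'|_K$ extends to an analytic inverse $\xi(v)$
of $\Lambda'$ near $\bar I$, and $\xi(\bar I)$ satisfies (A1). For
$v=\al/t\in\bar I$ put
\[
k=|\xi(v)|,\qquad\tau=\sgn(\xi(v))\Lambda(k),\qquad\phi=t\tau-\al k.
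\]
Then
\begin{equation}\label{phase}
\tau^2=k+k^3,\quad\tau'=vk',\quad2\tau v=1+3k^2,\quad\phi_t=\tau,\quad\phi_\al=-k.
\end{equation}
We shall also use
\[
\lambda=\frac{k^3(8+k^2+2k^4)}{16\tau(1-2k^2)},\qquad
\ell_n=nk(n-1)(nk^2-1).
\]
By (A1), there is a complex neighborhood of $\bar I$ on which $|\ell_n|\ge cn^3$
for all $n\ge2$.

Let $A(v)=|\Lambda''(\xi)|^{-1/2}e^{-\frac{i\pi}4\sgn\Lambda''(\xi)}\hat\varphi_+(\xi)$,
where $\xi=\xi(v)$. Put $\gamma=iA/\langle k\rangle$ if $\xi<0$ and
$\gamma=i\bar A/\langle k\rangle$ if $\xi>0$. Define
\[
a_+=t^{-1/2}\gamma(v)e^{i\Theta},\qquad\Theta=\lambda|\gamma|^2\log t=-\sgn(\xi)S_+(t,\xi).
\]
This function is supported in the cone $\Omega=\{\al/t\in\Lambda'(K)\}$, and
\begin{equation}\label{ode}
\cT a_+=i\lambda|a_+|^2a_+,\qquad\cT=\pt_t+\frac\al t\pt_\al+\frac1{2t}.
\end{equation}

\begin{proposition}\label{stat}
Let $\eta_+=\jD^{-1}\re u_+$ and $\psi_+=|D|^{-1/2}\im u_+$. For $t\ge3$ and every $m$,
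\[
\|\eta_+-\im(a_+e^{i\phi})\|_{H^m}+\big\|\psi_+-\re\big(\tfrac\tau ka_+e^{i\phi}\big)\big\|_{H^m}
\le Ct^{-1}(\log t)^4.
\]
\end{proposition}

\begin{proof}[Proof of Proposition \ref{stat}]
Let $q$ be smooth near $K$. The $C^4$ norm of $q\hat\varphi_+e^{iS_+}$ is
$O((\log t)^4)$. For $v=x/t$ near $\Lambda'(K)$, stationary phase
\cite[Theorem 7.7.5]{Ho} gives
\[
q(D)u_+=t^{-1/2}q(\xi)A(v)e^{iS_+(t,\xi)}e^{i(x\xi-t\Lambda(\xi))}+O(t^{-3/2}(\log t)^4).
\]
For the other values of $v$, two integrations by parts give the bound
$C(t+|x|)^{-2}(\log t)^2$. The error is thus $O(t^{-1}(\log t)^4)$ in $L^2$.
Replacing $q$ by $\xi^lq$ gives the same bound in $H^m$. Finally take
$q=\langle\xi\rangle^{-1}$ and $q=|\xi|^{-1/2}$, and note that
$x\xi-t\Lambda=-\sgn(\xi)\phi$.
\end{proof}

Amplitudes will be measured by the following norms, which depend on $t\ge1$:
\[
\|f\|_r=\sum_{i,l\ge0}\frac{(rt)^{i+l}}{(i!\,l!)^s}\,|\pt_t^i\pt_\al^lf(t)|_t,\qquad
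|g|_t^2=t^{-1}\|g\|_{L^2}^2+t\|g_\al\|_{L^2}^2.
\]
Fix $0<k_0<\min_{\bar I}k$, and let $P_0$ be the projection onto the
frequencies in $(-\infty,-k_0]$.

\begin{lemma}\label{gev}
There is $r_0\in(0,1/2]$ such that the following hold for $r_0/4\le r'<r\le r_0$.

\noindent(i) We have $\|fg\|_r\le C\|f\|_r\|g\|_r$ and
\begin{gather*}
\|\pt_tf\|_{r'}+\|\pt_\al f\|_{r'}\le Ct^{-1}(r-r')^{-s}\|f\|_r,\\
\|\pt_t^i\pt_\al^lf\|_{L^p}\le C_{i,l}\,t^{1/p-i-l}\|f\|_r,\qquad2\le p\le\infty.
\end{gather*}

\noindent(ii) Let $f$ be supported in $\Omega$. Multiplication of $f$ by
$\gamma$, or by a bounded analytic function of $v$ on a fixed complex
neighborhood of $\bar I$, is bounded for $\|\cdot\|_r$. Moreover
\[
\|e^{\pm i\Theta}f\|_r\le Ct^{\ep/4}\|f\|_r,\qquad\|a_+\|_r\le Ct^{-1/2+\ep}.
\]

\noindent(iii) Let $f$ be supported in $\Omega$. Uniformly in $n\ge1$,
\[
\|(1-P_0)(fe^{in\phi})\|_{H^m}\le Ce^{-ct^{1/s}}\|f\|_r.
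\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{gev}]
(i) The norm $|\cdot|_t$ is the $H^1$ norm in the variable $v$. The claims
follow from Sobolev's inequality, from the Leibniz rule with
$\binom nl\le\binom nl^s$, and from
$\sup_l(l+1)^s(r'/r)^l\le C(r-r')^{-s}$.

(ii) Define $\|g\|_r^\infty$ like $\|g\|_r$, with the supremum over
$v\in\bar I$ in place of $|\cdot|_t$. Then
\[
\|gf\|_r\le C(\|g\|_r^\infty+\|t\pt_\al g\|_r^\infty)\|f\|_r.
\]
If $g$ is a Gevrey function of $v$ of order $s$, these norms are independent of
$t$ and finite for small $r$. The terms of $\|\Theta\|_r^\infty$ with
$i+l\ge1$ add up to at most $Cr(1+\log t)$. Since $\Theta$ is real, Fa\`a di
Bruno's formula gives $\|e^{\pm i\Theta}\|_r^\infty\le e^{Cr(1+\log t)}$. It
suffices to take $r_0$ small.

(iii) At a frequency $\zeta\ge-k_0$, the Fourier transform of $fe^{in\phi}$ is
a constant multiple of
\[
t\int e^{i\omega\Psi(v)}f(t,tv)\,dv,\qquad\omega=t(n+|\zeta|),\quad
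\Psi=\frac{n(\tau-vk)-v\zeta}{n+|\zeta|}.
\]
The phase $\Psi$ is uniformly analytic near $\bar I$, and
$|\Psi'|=|nk+\zeta|/(n+|\zeta|)\ge c$. Take $\Psi$ as the new variable on each
component of $I$. The amplitude remains Gevrey of order $s$, with uniform
constants. After $l$ integrations by parts we get the bound
$tC^{l+1}(l!)^s\omega^{-l}\|f\|_r$. Choose $l\approx c\omega^{1/s}$ and
integrate the square of this bound against $\langle\zeta\rangle^{2m}d\zeta$.
\end{proof}

The refinement requires two linear equations to be solved from $t=\infty$. The
first is the linearization of (\ref{ode}), namely $\cT_+y=f$ with
\[
\cT_+y=\cT y-i\lambda(2|a_+|^2y+a_+^2\bar y).
\]
The second governs the non-oscillating part of the wave.

\begin{lemma}\label{solve}
Let $r_0/4\le r\le r_0$. The following hold whenever the integrals converge.

\noindent(i) If $f$ is supported in $\Omega$, then $\cT_+y=f$ has a solution
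$y=\mathcal If$ supported in $\Omega$, and
\[
\|\mathcal If\|_r(t)\le C\int_t^\infty(t'/t)^{1/2}(t')^{\ep}\|f\|_r(t')\,dt'.
\]

\noindent(ii) If $f$ and $g$ are holomorphic, then
\[
W_t+Q_\al=f,\qquad Q_t-i\jD^2W=g
\]
has a holomorphic solution for which
$\mathcal S(f,g):=(W,|D|^{1/2}\jD^{-1}Q)$ satisfies
\[
\|\mathcal S(f,g)\|_r(t)\le C\|g\|_r(t)
+C\int_t^\infty(t'/t)^{1/2}(\|f\|_r+\|g_t\|_r)(t')\,dt'.
\]
The maps $\mathcal I$ and $\mathcal S$ are real linear.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{solve}]
(i) Put $y=t^{-1/2}e^{i\Theta}\tilde y$. Along each ray the equation becomes
\[
\frac{d\tilde y}{dt}=\frac1t\Gamma\tilde y+t^{1/2}e^{-i\Theta}f,\qquad
\Gamma\tilde y=2i\lambda\gamma\re(\bar\gamma\tilde y).
\]
Since $\lambda$ is real, $\Gamma^2=0$. Hence we may take
\[
\mathcal If=-te^{i\Theta}\int_1^\infty z^{1/2}(1-\Gamma\log z)
\big[e^{-i\Theta}f\big](zt,z\al)\,dz.
\]
The norm of $f(z\,\cdot,z\,\cdot)$ at time $t$ equals that of $f$ at time $zt$.
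The estimate now follows from Lemma \ref{gev} (ii).

(ii) Put $\tilde W=W-i\jD^{-2}g$, $q=|D|^{1/2}\jD^{-1}Q$ and
$h=f-i\jD^{-2}g_t$. For holomorphic functions the system reads
$(\pt_t\mp i\Lambda(D))(\tilde W\pm q)=h$. We take
\[
\tilde W\pm q=-\int_0^\infty e^{\mp iz\Lambda(D)}h(t+z)\,dz.
\]
This formula commutes with $\pt_t$ and $\pt_\al$. The estimate follows because
$|\cdot|_t\le(t'/t)^{1/2}|\cdot|_{t'}$ for $t'\ge t$.
\end{proof}

Our last linear estimate concerns the linearization at a solution. The choice
of unknowns is classical, see \cite{La,HIT}. We need the growth rate to be
controlled by an $L^p$ norm with large $p$, so we give the proof.

\begin{proposition}\label{lin}
Let $2\le p<\infty$. Let $U$ be a smooth solution of $\cE(U)=0$ for which
$d(t)=\|\pt_\al U(t)\|_{W^{5,p}}$ is sufficiently small. There are quadratic
forms $E_t$, uniformly equivalent to $\|\cdot\|_{\cH^0}^2$, such that every
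smooth solution of $\pt_tV=(\cA+\cN'(U))V+S$ satisfies
\[
\Big|\frac d{dt}E_t(V)\Big|\le Cd(t)E_t(V)+CE_t(V)^{1/2}\|S\|_{\cH^0}.
\]
\end{proposition}

\begin{proof}[Proof of Proposition \ref{lin}]
Write $V=(w,q)$ and $S=(f,g)$. Define real functions $\nu_0,\nu,\omega$ by
\[
w=(\nu_0+i\nu)J^{-1/2}Z_\al,\qquad r=q-Rw,\qquad\omega=\re r,
\]
and put
\[
E_t(V)=\int\big(\omega|D|\omega+J^{1/2}\nu^2+J^{-1/2}\nu_\al^2\big)\,d\al.
\]
Both $\nu-\im w$ and $Rw$ are bounded in $H^1$ by $Cd\|w\|_{H^1}$. This proves
the equivalence of norms.

The equation $\cE^1=0$ can be written $Z_t=\bar R-bZ_\al$, where
$b=2\re P[Q_\al/J]$ is real. Let $D_t=\pt_t+b\pt_\al$ and
$\mathcal D=J^{-1/2}\pt_\al$. We linearize the two identities (\ref{real}). For
the first we use
\begin{gather*}
\im(\bar Z_\al w_t+\bar w_\al Z_t)=\pt_t\im(\bar Z_\al w)+\pt_\al\im(Z_t\bar w),\\
\im(Z_t\bar w+q)=\im r+bJ^{1/2}\nu,\qquad\im r_\al=-|D|\omega.
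\end{gather*}
For the second we use that the variation of $R$ is $(r_\al+R_\al w)/Z_\al$, and
that the variation of $\kappa$ is
$\mathcal D^2\nu+\kappa^2\nu+\nu_0\mathcal D\kappa$. The result is
\begin{align*}
\pt_t(J^{1/2}\nu)+\pt_\al(bJ^{1/2}\nu)&=|D|\omega+\im(\bar Z_\al f),\\
D_t\omega+\nu-\mathcal D^2\nu&=h+\re(g-Rf),
\end{align*}
where $h=\nu-\im w-\re(wD_tR)+\kappa^2\nu+\nu_0\mathcal D\kappa$.

Since $P$ is bounded on $L^p$, the equation for $U$ and Sobolev's inequality give
\[
\|b\|_{W^{2,\infty}}+\|\kappa\|_{W^{2,\infty}}+\|J_t\|_{W^{1,\infty}}
+\|D_tR\|_{W^{1,\infty}}\le Cd.
\]
In particular $\|h\|_{H^1}\le Cd\|w\|_{H^1}$. Now
\[
\frac12\frac d{dt}E_t(V)=\int\omega_t|D|\omega\,d\al
+\int(\nu-\mathcal D^2\nu)J^{1/2}\nu_t\,d\al+O(dE_t).
\]
When we insert the equations, the two terms
$\pm\int(\nu-\mathcal D^2\nu)|D|\omega$ cancel. The remaining terms in the
second integral, other than the source, are $O(d\|\nu\|_{H^1}^2)$ after
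integration by parts. The term containing $h$ is $O(dE_t)$, and the sources
contribute $O(E_t^{1/2}\|S\|_{\cH^0})$.

We are left with $\int b\,\omega_\al|D|\omega=-\frac12\im\int b\,r_\al^2$.
Extend $r$ analytically to $\{\al+iy:y<0\}$. Then
\[
\int b\,r_\al^2\,d\al=\iint_{y<0}b(\al)\,\pt_y(r_\al^2)\,d\al\,dy
=-i\iint_{y<0}b_\al r_\al^2\,d\al\,dy.
\]
This is at most $\|b_\al\|_{L^\infty}\||D|^{1/2}r\|_{L^2}^2\le CdE_t$.
\end{proof}

\section{The Refined Asymptotic Profile}

The aim of this section is the following result.

\begin{proposition}\label{app}
There is a holomorphic pair $U_a=(W_a,Q_a)$, defined for large $t$ and smooth
with values in every $\cH^m$, such that for all $i,m\ge0$ and $2\le p\le\infty$,
\begin{align}
\|\pt_t^i\cE(U_a)\|_{\cH^m}&\le Ce^{-t^\rho},\label{a1}\\
\|\pt_t^iW_a\|_{W^{m,p}}+\|\pt_t^i\pt_\al Q_a\|_{W^{m,p}}&\le Ct^{1/p-1/2},\label{a2}\\
\|U_a-(1,\tau/k)a_+e^{i\phi}\|_{\cH^m}&\le Ct^{-\beta}.\label{a3}
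\end{align}
\end{proposition}

We begin by eliminating $Q$. Define the following functions of $W$ alone:
\begin{gather*}
\cB=P[\bar W_\al W_t-W_\al\bar W_t],\qquad\tilde R=-(W_t+\cB)/Z_\al,\\
\cC=-W_t\tilde R+P\big[|\tilde R|^2-2\kappa+2\im W_{\al\al}\big].
\end{gather*}
Put $e^1=W_t+Q_\al+\cB$ and $e^2=Q_t-i\jD^2W+\cC$. Using (\ref{real}), we find
\begin{equation}\label{eE}
\begin{gathered}
\cE^1=2iZ_\al P[J^{-1}\im e^1],\qquad R-\tilde R=e^1/Z_\al,\\
\cE^2=e^2+R\cE^1-W_t(R-\tilde R)+P[|R|^2-|\tilde R|^2].
\end{gathered}
\end{equation}
It is therefore enough to make $e^1$ and $e^2$ small. Moreover
\begin{equation}\label{scalar}
\pt_\al e^2-\pt_te^1=\cM-LW=:\Delta,
\end{equation}
where $L=\pt_t^2+i\pt_\al-i\pt_\al^3$ and $\cM=\pt_\al\cC-\pt_t\cB$.

We work with series $f=\sum_{n\in\mathbb Z}f_n(t,\al)e^{in\theta}$ in an
auxiliary angle $\theta$, where $f_n$ is supported in $\Omega$ for $n\ne0$. Put
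\[
\|f\|_r=\sum_ne^{|n|}\|f_n\|_r,\qquad
\|f\|_{r,3}=\sum_n\langle n\rangle^3e^{|n|}\|f_n\|_r.
\]
By Lemma \ref{gev}, $\|\cdot\|_r$ is an algebra norm up to a constant. On such
series we interpret $\pt_t$, $\pt_\al$ and $P$ as
\[
\pt_t+\tau\pt_\theta,\qquad\pt_\al-k\pt_\theta,\qquad
f\mapsto Pf_0+\sum_{n\ge1}f_ne^{in\theta}.
\]
These three operators commute, and the last one is bounded. This gives a
meaning to $\cB$, $\cC$, $\cM$ and $\Delta$ when $W$ is a small series.

By the Leibniz rule, each of $\cB$, $\cC$, $\pt_t\cC$ and $\cM$ is a convergent
power series built from products, conjugation and $P$. Its variables are the
derivatives of $W$ of order one to three, and it starts with quadratic terms. A
superscript $\circ$ means that these derivatives are computed with
$\tau\pt_\theta$ and $-k\pt_\theta$ only. A derivative in $(t,\al)$ which falls
on a coefficient $f_n$, or on $k$ or $\tau$, is called \emph{slow}.

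A direct computation gives
\begin{equation}\label{Ln}
(LW)_n=\ell_nW_n+L_n'W_n\quad(n\ge2),\qquad(LW)_1=2i\tau\cT W_1+L''W_1.
\end{equation}
Every term of $L_n'$ contains a slow derivative and is $O(n^2)$. Every term of
$L''$ contains at least two slow derivatives. Indeed, the terms of $(LW)_1$
with exactly one slow derivative are
\[
2i\tau\pt_tW_1+i(1+3k^2)\pt_\al W_1+i(\tau_t+3kk_\al)W_1.
\]
By (\ref{phase}), $1+3k^2=2\tau v$ and
$\tau_t+3kk_\al=k'(3k-v^2)/t=\tau/t$.

The unknown will be $X=(a,Y,W_0,q_0)$. Here $Y=\sum_{n\ge2}Y_ne^{in\theta}$,
the functions $W_0$ and $q_0$ are holomorphic, and
\begin{equation}\label{ansatz}
W=W_0+ae^{i\theta}+c_2a^2e^{2i\theta}+Y,\qquad c_2=\frac{ik(2-k^2)}{2(2k^2-1)}.
\end{equation}
For such $W$, the series $\cB$ and $\cC$ have no negative harmonics, and
$\cB_0$, $\cC_0$ are holomorphic. The next lemma is the classical Stokes
expansion (compare \cite{DR}) in our variables.

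\begin{lemma}\label{stokes}
We have $\cB^\circ=0$ and $(\pt_t\cC)^\circ_0=0$. Moreover
\[
\cM^\circ=-2\tau\lambda|a|^2ae^{i\theta}+\ell_2c_2a^2e^{2i\theta}
+c_3a^3e^{3i\theta}+\cR(a,Y),
\]
where $c_3$ is analytic in $v$. Each term of the power series $\cR$ either has
degree at least four in $(a,\bar a)$, or contains a factor coming from $Y$ and
at least one more factor.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{stokes}]
Put $x=-k\pt_\theta W$. Without slow derivatives we have $W_\al=x$ and
$W_t=-(\tau/k)x$. Hence the argument of $P$ in $\cB$ vanishes identically, and
$\tilde R^\circ=(\tau/k)x/(1+x)$. The series $(\pt_t\cC)^\circ$ and $\cM^\circ$
are obtained by applying $P$ to $\theta$-derivatives. They have no zero
harmonic and do not depend on $W_0$.

It remains to take $Y=0$ and to compute up to degree three in $a$. Then
$x=x_1e^{i\theta}+x_2e^{2i\theta}$, with
\[
x_1=-ika,\qquad x_2=\frac{2-k^2}{1-2k^2}\,x_1^2.
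\]
Write $\log(1+x)=x_1e^{i\theta}+(x_2-\frac12x_1^2)e^{2i\theta}+\cdots$, and let
$y_1,y_2$ be the real parts of these two terms. Apart from a cubic term in the
harmonics $\pm3$,
\[
-2\kappa^\circ=2k\big(y_1+2y_2-y_1^2-3y_1y_2+\tfrac12y_1^3\big)+O(|a|^4).
\]
Also $x/(1+x)=x_1e^{i\theta}+(x_2-x_1^2)e^{2i\theta}+\cdots$. Collecting
harmonics, we obtain modulo $O(|a|^4)$
\begin{align*}
\cC_2^\circ&=\Big(\frac{\tau^2}{k^2}-\frac{3k}2\Big)x_1^2=\frac{2-k^2}{2k}x_1^2,\\
\cC_1^\circ&=\Big(\frac{\tau^2}{k^2}-\frac{3k}2\Big)x_2\bar x_1
-\Big(\frac{\tau^2}{k^2}-\frac{9k}8\Big)|x_1|^2x_1
=\frac{8+k^2+2k^4}{8k(1-2k^2)}|x_1|^2x_1.
\end{align*}
The lemma follows from $\cM_n^\circ=-ink\,\cC_n^\circ$.
\end{proof}

We now define the iteration. Put $y=a-a_+$ and
\[
G_1(X)=\cT_+y+\frac{\Delta_1}{2i\tau},\qquad
G_n(X)=Y_n+\frac{\Delta_n}{\ell_n}\quad(n\ge2).
\]
By (\ref{ode}), (\ref{Ln}) and Lemma \ref{stokes}, the leading terms cancel:
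\begin{align}
G_1&=i\lambda(2a_+|y|^2+\bar a_+y^2+|y|^2y)
+\frac{\cR_1+(\cM-\cM^\circ)_1-L''a}{2i\tau},\label{G1}\\
G_n&=\ell_n^{-1}\big(1_{\{n=3\}}c_3a^3+\cR_n+(\cM-\cM^\circ)_n-L_n'W_n\big).\label{Gn}
\end{align}
Let $X^1=(a_+,0,0,0)$ and $X^{j+1}=\Phi(X^j)$, where
\[
\Phi(X)=\Big(a_++\mathcal IG_1,\ \sum_{n\ge2}G_ne^{in\theta},\ \mathcal S(-\cB_0,-\cC_0)\Big).
\]
Each step uses a smaller radius and a later initial time. We set
$r_j=\frac{r_0}2(1+j^{-\delta})$, $T_j=T_*j^{1/\rho}$ and
\[
|X|_j=\|a\|_{r_j}+\|W_0\|_{r_j}+\|q_0\|_{r_j}+t^{1/2+3\delta}\|Y\|_{r_j,3}.
\]

\begin{lemma}\label{iter}
If $T_*$ is large enough, then for all $j\ge1$ and $t\ge T_j$,
\begin{equation}\label{ind}
|X^{j+1}-X^j|_{j+1}\le t^{-m_j},\qquad m_j=1-6\delta+\delta j.
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{iter}]
All constants in this proof are independent of $j$ and $T_*$. Let $t\ge T_j$,
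so that $j\le t^\rho$, and put $\zeta=j^{s'}/t$. From (\ref{par}) we get
\begin{equation}\label{zeta}
\zeta^2\le jt^{-1-20\delta},\qquad\zeta\le jt^{-3/4},\qquad\zeta\le t^{-1/4}.
\end{equation}
We have $r_j-r_{j+1}\ge cj^{-1-\delta}$. By Lemma \ref{gev}, when we pass from
the radius $r_j$ to $r_{j+1}$, each of up to three slow derivatives contributes
a factor $C\zeta$. In particular, for a derivative $\pt W$ of order one to three,
\begin{equation}\label{jet}
\|(\pt W)^\circ\|_{r_{j+1}}\le C\|W\|_{r_j,3},\qquad
\|\pt W-(\pt W)^\circ\|_{r_{j+1}}\le C\zeta\|W\|_{r_j,3}.
\end{equation}

Consider first $j=1$, where $\zeta=1/t$. For $X=X^1$, Lemma \ref{stokes} and
(\ref{G1}), (\ref{Gn}), (\ref{jet}) give
\begin{gather*}
\|G_1\|_{r_2}+\|\cB_0\|_{r_2}+\|\pt_t\cC_0\|_{r_2}\le Ct^{-2+4\ep},\qquad
\|\cC_0\|_{r_2}\le Ct^{-1+2\ep},\\
\Big\|\sum_{n\ge2}G_ne^{in\theta}\Big\|_{r_2,3}\le Ct^{-3/2+3\ep}.
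\end{gather*}
By Lemma \ref{solve}, $|X^2-X^1|_2\le Ct^{-1+4\delta}$. This proves (\ref{ind})
for $j=1$ if $T_*$ is large.

Now let $j\ge2$ and assume (\ref{ind}) for the smaller indices. Summing a
geometric series, we see that $X^j$ and $X^{j-1}$ lie in the convex set
\begin{equation}\label{ball}
|X-X^1|_j\le2t^{-1+5\delta}.
\end{equation}
On this set $\|W\|_{r_j,3}\le Ct^{-1/2+\ep}$,
$\|y\|_{r_j}\le2t^{-1+5\delta}$ and $\|Y\|_{r_j,3}\le2t^{-3/2+2\delta}$. In
particular all the power series converge.

Denote by $[f]$ the difference between the values of $f$ at $X^j$ and at
$X^{j-1}$. Put $w=t^{-m_{j-1}}$. By the induction hypothesis,
\[
\|[W]\|_{r_j,3}\le Cw,\qquad\|[Y]\|_{r_j,3}\le t^{-1/2-3\delta}w.
\]
Our power series vanish to second order. Hence (\ref{jet}) and Lemma
\ref{stokes} give the following bounds, at the radius $r_{j+1}$:
\begin{align*}
\|[\cM-\cM^\circ]\|+\|[\cB_0]\|+\|[\pt_t\cC_0]\|&\le Ct^{-1/2+\ep}\zeta w,\\
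\|[\cC_0]\|&\le Ct^{-1/2+\ep}w,\\
\|[\cR]\|&\le C\big(t^{-3/2+2\delta}+t^{-1/2+\ep}t^{-1/2-3\delta}\big)w,\\
\|[L''a]\|&\le C\zeta^2w,\\
\sum_{n\ge2}e^n\|[L_n'W_n]\|&\le Ct^{-1/2+\ep}\zeta w.
\end{align*}
In the last line we used that only $c_2a^2$ and $Y$ enter the harmonics
$n\ge2$. The first term of (\ref{G1}) changes by at most
$Ct^{-3/2+6\delta}w$, and $a^3$ changes by at most $Ct^{-1+2\ep}w$. By
(\ref{zeta}) and $|\ell_n|\ge cn^3$, we conclude that
\begin{align}
\|[G_1]\|+\|[\cB_0]\|+\|[\pt_t\cC_0]\|&\le Cjt^{-1-3\delta+\ep}w,\label{s1}\\
t^{1/2+3\delta}\Big\|\sum_{n\ge2}[G_n]e^{in\theta}\Big\|_{r_{j+1},3}&\le Ct^{-1/4+4\delta}w.\label{s2}
\end{align}

The factor $j$ in (\ref{s1}) is removed by the integration in time. Indeed,
$m_{j-1}-\frac12\ge\delta j$ and $3\delta-2\ep\ge2\delta$, so
\[
\int_t^\infty(t'/t)^{1/2}j\,(t')^{-1-3\delta+2\ep-m_{j-1}}\,dt'
\le\delta^{-1}t^{-2\delta-m_{j-1}}.
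\]
Lemma \ref{solve}, (\ref{s1}) and (\ref{s2}) now yield
$|X^{j+1}-X^j|_{j+1}\le Ct^{-2\delta-m_{j-1}}$. This is at most $t^{-m_j}$
provided that $T_*^\delta\ge C$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{app}]
Let $j\ge2$ and $t\ge T_j$. We call a function \emph{negligible} if each of its
derivatives in $(t,\al)$ is $O(t^{C-\delta j}+e^{-ct^{1/s}})$ in $L^2$, with
constants independent of $j$. Since $r_j>r_0/2$, we can apply Lemma \ref{gev}
with radii between $r_0/4$ and $r_0/2$. This makes all the constants below
independent of $j$.

For a series $f$ put
\[
f^\phi=\sum_{n\in\mathbb Z}f_ne^{in\phi},\qquad f^\phi_>=\sum_{n\ge1}f_ne^{in\phi}.
\]
The substitution $f\mapsto f^\phi$ respects products, conjugation and
derivatives. By Lemma \ref{gev} (iii) and its complex conjugate, it respects $P$
up to a negligible error. For the same reason $(1-P_0)f^\phi_>$ is negligible.

Let $W$ be the series (\ref{ansatz}) associated with $X^j$, and let
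$Q_0=|D|^{-1/2}\jD q_0$. Define the holomorphic pair $U^j=(W^j,Q^j)$ by
\[
W^j=W_0+P_0W^\phi_>,\qquad Q^j=Q_0-\pt_\al^{-1}P_0(W_t+\cB)^\phi_>.
\]
Then $W^j-W^\phi$ is negligible. Hence $\cB(W^j)$ and $\cC(W^j)$ differ from
$\cB^\phi$ and $\cC^\phi$ by negligible functions. The pair $(W_0,Q_0)$ solves
the system of Lemma \ref{solve} (ii) with the source $-(\cB_0,\cC_0)$ computed
at $X^{j-1}$. Therefore, by (\ref{scalar}), we have modulo negligible functions
\begin{align*}
e^1(U^j)&=\cB_0(X^j)-\cB_0(X^{j-1}),\\
e^2(U^j)&=\cC_0(X^j)-\cC_0(X^{j-1})+\pt_\al^{-1}P_0\Delta^\phi_>.
\end{align*}
By the definition of $\Phi$,
\[
\Delta_1(X^j)=2i\tau\cT_+(a^{j+1}-a^j),\qquad
\Delta_n(X^j)=\ell_n(Y_n^{j+1}-Y_n^j)\quad(n\ge2).
\]
Lemma \ref{iter} thus shows that $e^1(U^j)$ and $e^2(U^j)$ are negligible. By
(\ref{eE}), so is $\cE(U^j)$. Lemma \ref{iter} also gives
\begin{equation}\label{diff}
\|\pt_t^i(U^{j+1}-U^j)\|_{\cH^m}\le Ct^{C-\delta j},\qquad t\ge T_{j+1}.
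\end{equation}

Next, (\ref{ball}) and Lemma \ref{gev} (i) show that
\[
W^j=a_+e^{i\phi}+O(t^{1/p-1+5\delta}),\qquad
\pt_\al Q^j=-i\tau a_+e^{i\phi}+O(t^{1/p-1+5\delta})
\]
in $W^{m,p}$, together with time derivatives. Here we used
$\pt_\al Q_0=-\pt_tW_0-\cB_0(X^{j-1})$. Since $|a_+|\le Ct^{-1/2}$ and slow
derivatives of $a_+$ decay faster, (\ref{a2}) holds for $U^j$. In addition,
$\||D|^{1/2}Q_0\|_{H^m}\le Ct^{-1/2+5\delta}$ and
\[
\big\|\pt_\al\big(\tfrac\tau ka_+e^{i\phi}\big)+i\tau a_+e^{i\phi}\big\|_{H^m}\le Ct^{-1+\ep}.
\]
As $\beta\le\frac12-5\delta$, (\ref{a3}) holds for $U^j$ as well.

Finally, let $\chi$ be smooth, with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on
$[2,\infty)$. Define the locally finite sum
\[
U_a=U^2+\sum_{j\ge2}\chi(t/T_{j+1})(U^{j+1}-U^j).
\]
For large $t$, let $j$ be the largest index with $2T_j\le t$, so that
$j\ge ct^\rho$. By (\ref{diff}), $U_a-U^j$ and its time derivatives are
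$O(t^{C-\delta j})$ in $\cH^m$. Since $1/s>\rho$, we have
\[
t^{C-\delta j}+e^{-ct^{1/s}}\le Ce^{-t^\rho}.
\]
The estimates for $U^j$ now imply (\ref{a1}), (\ref{a2}) and (\ref{a3}).
\end{proof}

\section{Proof of Theorem \ref{main}.}

Let $m=N+6$, $p=2/\delta$ and $\mu=\frac12-\frac1p$. Note that $1-\mu<\rho$.
The time $T$ will be chosen large, and the constants below do not depend on $T$
or on $t_1$.

For $t_1>T$, choose a holomorphic pair $U(t_1)\in H^\infty\times H^\infty$ with
\[
\|U(t_1)-U_a(t_1)\|_{\cH^{3m/2}}\le e^{-t_1}.
\]
It suffices to remove the very low frequencies of $Q_a(t_1)$. Let $U$ be the
backward solution given by Lemma \ref{loc}. The difference $V=U-U_a$ solves
\begin{equation}\label{V}
\pt_tV=\cA V+\cA_1(t)V+\mathcal Q(t,V)-\cE(U_a),
\end{equation}
where
\[
\cA_1(t)=\cN'(U_a),\qquad
\mathcal Q(t,V)=\int_0^1(1-z)\cN''(U_a+zV)[V,V]\,dz.
\]

The operator $\cA_1$ is a finite sum of compositions of derivatives,
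multiplications, conjugation and $P$. The multipliers are smooth functions of
$\pt_\al U_a$, $\pt_\al^2W_a$ and $F(U_a)$. By (\ref{a2}) and the boundedness
of $P$ on $L^p$, each multiplier differs from its value at $U=0$ by
$O(t^{-\mu})$ in $L^\infty$, together with all derivatives. Since $\cN'(0)=0$,
we obtain
\begin{equation}\label{A1}
\|\pt_t^i\cA_1(t)\|_{\cH^{\sigma+3/2}\to\cH^\sigma}\le Ct^{-\mu},\qquad i,\sigma\ge0.
\end{equation}

Put
\[
\|V\|_*=\sum_{j=0}^m\|\pt_t^jV\|_{\cH^{3(m-j)/2}}.
\]
Differentiating (\ref{V}) successively at $t=t_1$ gives
$\|V(t_1)\|_*\le Ce^{-t_1^\rho}$. Let $[t_0,t_1]\subset[T,t_1]$ be an interval
on which the solution exists and
\begin{equation}\label{boot}
\|V(t)\|_*\le t^{-1}.
\end{equation}
On this interval $\|\pt_\al U\|_{W^{5,p}}\le Ct^{-\mu}$. Hence Proposition
\ref{lin} applies if $T$ is large.

We first recover space derivatives from time derivatives. For $0\le j\le m-1$,
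apply $\pt_t^j$ to (\ref{V}) and take the norm in $\cH^{3(m-j-1)/2}$. By
(\ref{ell}), (\ref{a1}), (\ref{A1}) and (\ref{boot}),
\begin{align*}
\|\pt_t^jV\|_{\cH^{3(m-j)/2}}\le C\big(&\|\pt_t^{j+1}V\|_{\cH^{3(m-j-1)/2}}
+\|\pt_t^jV\|_{\cH^0}\\
&+t^{-\mu}\|V\|_*+e^{-t^\rho}\big).
\end{align*}
We use this for $j=m-1,\dots,0$ and absorb the term $t^{-\mu}\|V\|_*$. This gives
\begin{equation}\label{star}
\|V\|_*\le CH+Ce^{-t^\rho},\qquad H^2=\sum_{j=0}^mE_t(\pt_t^jV).
\end{equation}

Next, for $0\le j\le m$ we have
\[
\pt_t(\pt_t^jV)=(\cA+\cN'(U))\pt_t^jV+S_j,
\]
where
\[
S_j=[\pt_t^j,\cA_1]V+\big(\pt_t^j\mathcal Q-(\cN'(U)-\cA_1)\pt_t^jV\big)-\pt_t^j\cE(U_a).
\]
The first two terms contain only $\pt_t^iV$ with $i\le m-1$, and these are
bounded in $\cH^{3/2}$ by $\|V\|_*$. The second term is at least quadratic in
them. Hence
\[
\|S_j\|_{\cH^0}\le Ct^{-\mu}\|V\|_*+Ce^{-t^\rho}.
\]
By Proposition \ref{lin} and (\ref{star}),
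$|(H^2)'|\le CH(t^{-\mu}H+e^{-t^\rho})$. Since $1-\mu<\rho$, Gronwall's
inequality and (\ref{star}) yield
\begin{equation}\label{final}
\|V(t)\|_*\le Ce^{Ct_1^{1-\mu}-t_1^\rho}+Ce^{-t^\rho}
+C\int_t^{t_1}e^{Cz^{1-\mu}-z^\rho}\,dz\le Ce^{-t^\rho/2}.
\end{equation}
For large $T$ this improves (\ref{boot}). By continuity and Lemma \ref{loc},
the solution exists on $[T,t_1]$ and satisfies (\ref{final}) there.

We now let $t_1\to\infty$. Let $U$ and $\tilde U$ be the solutions associated
with $t_1<t_2$, and put $\tilde V=\tilde U-U$. On $[T,t_1]$ we have
$\pt_t\tilde V=(\cA+\cN'(U))\tilde V+S$, where
\[
\|S\|_{\cH^0}\le C\|\tilde V\|_{\cH^{3/2}}^2
\le C\|\tilde V\|_{\cH^0}\|\tilde V\|_{\cH^3}\le Ct^{-1}\|\tilde V\|_{\cH^0}.
\]
Proposition \ref{lin} and (\ref{final}) give
\[
\sup_{T\le t\le t_1}\|\tilde V(t)\|_{\cH^0}\le Ce^{Ct_1^{1-\mu}-t_1^\rho/2}\longrightarrow0.
\]
By interpolation with (\ref{final}), the solutions converge in $\cH^{N+5}$,
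locally uniformly in time. The limit $U\in C([T,\infty);\cH^{N+5})$ solves
$\cE(U)=0$ and satisfies
\begin{equation}\label{lim}
\|U(t)-U_a(t)\|_{\cH^{N+5}}\le Ce^{-t^\rho/2}.
\end{equation}

It remains to return to the original variables. By (\ref{a2}) and (\ref{lim}),
\[
\|W\|_{W^{N+3,\infty}}+\|Q_\al\|_{W^{N+2,\infty}}\le Ct^{-1/2},\qquad
\|\pt_\al U\|_{H^{N+2}}\le C.
\]
Thus $\al\mapsto\al+\re W$ has an inverse $x\mapsto x+h(t,x)$ with
$\|h\|_{W^{N+2,\infty}}\le Ct^{-1/2}$. The relations (\ref{conf}) then define a
solution $(\eta,\psi)$ of (\ref{WW}) which satisfies (\ref{decay}). The formula
\[
f(x+h)-f(x)=h\int_0^1f'(x+zh)\,dz
\]
shows that
\[
\|\eta-\im W\|_{H^{N+1}}+\|\psi-\re Q\|_{H^{N+1}}\le Ct^{-1/2}.
\]
Combining this with (\ref{lim}), (\ref{a3}) and Proposition \ref{stat}, we obtain
\[
\|u-u_+\|_{H^N}\le\|\eta-\eta_+\|_{H^{N+1}}+\||D|^{1/2}(\psi-\psi_+)\|_{H^N}\le Ct^{-\beta}.
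\]
This is (\ref{conv}), and Theorem \ref{main} is proved. \qed

\end{document}
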